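# On the diffusion of the adiabatic invariant in Hamiltonian systems with multiple separatrix crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Hamiltonian system with one degree of freedom and a symmetric separatrix, such as a pendulum, whose parameter oscillates with a small frequency $\varepsilon$. Each separatrix crossing changes the action by a quantity of order $\varepsilon$. These jumps have long been expected to add up to a diffusion on times of order $\varepsilon^{-3}$, but for periodic modulation stability islands prevent this. We prove that the prediction becomes correct when the rate of modulation has a second frequency. For almost every smooth modulation of this kind, and for $\varepsilon\to0$ outside a set of density zero, the action converges in law to a diffusion process. Its coefficient is exactly the one given by the random phase approximation. The dynamics is deterministic, and only the initial data is random.

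## 1. Introduction

Consider a Hamiltonian $H(p,q,\lambda)$ with one degree of freedom whose parameter $\lambda$ varies at a rate of order $\varepsilon\ll1$. In a domain filled by closed level curves of $H$, the area enclosed by the current level curve (the *action*) is an adiabatic invariant. If the frozen system has a separatrix and the area inside it oscillates, then the trajectories in a zone of size of order one cross the separatrix again and again. The resulting *adiabatic chaos* occurs in plasma physics and in celestial mechanics [1, §6.4.7]. The basic example is a pendulum in a slowly oscillating gravitational field.

A single crossing is well understood. The action makes a jump determined by a parameter called the *pseudo-phase* [2, 3, 4], and there are formulas for this parameter [5, 6]. Neishtadt and Okunev [7] obtained the pseudo-phase for general non-Hamiltonian perturbations, with a view to multiple crossings. The corresponding jump was then found in [8].

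If successive pseudo-phases were independent and uniformly distributed, the action would perform a random walk. After $\sim\varepsilon^{-2}$ crossings, that is, after time $\sim\varepsilon^{-3}$, its distribution would obey a diffusion equation. This description was developed and tested numerically by Cary and Bruhwiler [9, 10]. We know of no smooth system with separatrix crossings for which it has been proved.

There are two obstacles. First, errors grow exponentially with the number of crossings, so the asymptotic formulas follow a chaotic trajectory through only $O(|\ln\varepsilon|)$ of them. Second, the independence hypothesis is false in the classical examples. For symmetric systems with periodic modulation, Neishtadt, Sidorenko and Treschev [11] found stability islands whose total area does not tend to zero with $\varepsilon$ (see also [12]). On these islands the action stays almost constant forever.

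In this paper we prove the diffusion law for the same symmetric systems when the rate of modulation depends quasi-periodically on time (Theorem 3.1). One extra frequency is enough, and the quasi-periodic component may be arbitrarily small. The theorem holds for almost every $C^\infty$ modulation, in the sense used in the theory of prevalence [13]. It covers the whole zone of crossings and gives convergence of the process on the time scale $\varepsilon^{-3}$.

Known diffusion limits for related deterministic systems rely on strong hyperbolicity. In [14] the fast motion is Anosov. In the model of scattering on resonances studied in [15], phases are stretched by a large power of $1/\varepsilon$. In our problem the stretching between crossings is of order one, and there is no invariant cone field.

We build a typical modulation from independent bumps at all scales. This device is taken from Chulaevsky's work on quasi-periodic Schrödinger operators [16]. That a very small noise can make a non-uniformly hyperbolic map tractable was shown in [17]. The use of the two-point motion and of a negative power of the distance comes from stochastic flows [18, 19]. We also use Lloyd's computation for Cauchy random variables [20] and Nash's method for transition densities [21].

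Section 2 describes the system and the predicted diffusion, and Section 3 states the results. Section 4 introduces the map over one crossing and an associated Markov chain. Section 5 gives a plan of the proofs, which occupy the rest of the paper.

## 2. Jumps of the action (overview)

Let $H$ be invariant under $\iota(p,q)=(-p,-q)$. Let the origin be a saddle with $H=0$ and eigenvalues $\pm a(\lambda)$. Set
$$A(h,\lambda)=\tfrac12\operatorname{area}\{H\le h\},\qquad T=\partial A/\partial h,\qquad S(\lambda)=A(0,\lambda).$$
We identify points exchanged by $\iota$. Under the assumptions below, each regular level of $H$ then becomes one closed curve with period $T$. The action $A$ is continuous across the separatrix. The area element is $dA\,d\varphi$, where $\varphi\in\mathbb T=\mathbb R/\mathbb Z$ is the angle variable.

Let $F$ be a $1$-periodic function with range $[\lambda_-,\lambda_+]$, and let $r>0$ be a function on $\mathbb T^2$. We study the system
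$$\dot q=H_p(p,q,F(\tau)),\qquad \dot p=-H_q(p,q,F(\tau)),\qquad \dot\tau=\frac{\varepsilon}{r(\tau,\theta)},\qquad \dot\theta=\alpha\dot\tau. \tag{2.1}$$
For Diophantine $\alpha$ and smooth $r$, the flow on $\mathbb T^2$ is smoothly conjugate to a linear one. Thus $\lambda=F(\tau)$ is quasi-periodic in time with two frequencies. It is periodic if $r$ does not depend on $\theta$.

Put $S_\pm=S(\lambda_\pm)$. A trajectory with $A\in(S_-,S_+)$ meets the separatrix once in each half-period of $F$, when $S(F(\tau))=A$. To leading order the action then changes by $\varepsilon\kappa f(\xi)$, where $\xi\in\mathbb T$ is the pseudo-phase and
$$f(\xi)=-\ln|2\sin\pi\xi|,\qquad \kappa=\frac{S'(\lambda)F'(\tau)}{a(\lambda)\,r}. \tag{2.2}$$
We have $\int f=0$ and $\int f^2=\pi^2/12$. Independent uniform pseudo-phases, together with conservation of area, therefore suggest the generator
$$\mathcal L=\frac{d}{dA}D(A)\frac d{dA},\qquad D(A)=\frac{\pi^2}{24}\Big(\frac{S'(\lambda)}{a(\lambda)}\Big)^2\sum_{\tau\in\mathbb T:\,F(\tau)=\lambda}F'(\tau)^2\int_0^1\frac{d\theta}{r(\tau,\theta)^2}, \tag{2.3}$$
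where $\lambda=S^{-1}(A)$. The unit of time here is $\varepsilon^{-2}$ periods of $F$. From now on $t$ denotes this rescaled time.

## 3. Results

### 3.1. Assumptions

- $H$ is real-analytic, with $(p,q)$ in the plane or on the cylinder and $\lambda$ near $[\lambda_-,\lambda_+]$. It is $\iota$-invariant, has compact sublevel sets, and satisfies $|H_\lambda|\le C(1+|H|)$.
- The level $H=0$ consists of the non-degenerate saddle at the origin and two separatrix loops exchanged by $\iota$. All other critical points are global minima. Each regular level is one closed curve or two closed curves exchanged by $\iota$.
- $S'>0$. Moreover, $h\,\partial T/\partial h<0$ whenever $h\ne0$ and $A\in[S_-,S_+]$.
- $F\in C^\infty$, with $F'>0$ on $(0,\frac12)$ and $F'<0$ on $(\frac12,1)$.
- $\langle n\alpha\rangle\ge cn^{-d}$ for all $n\ge1$, where $\langle\cdot\rangle$ denotes the distance to the nearest integer.

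The pendulum $H=p^2/2+\lambda(\cos q-1)$ with $\lambda>0$ satisfies the assumptions on $H$. For it $S=8\sqrt\lambda$ and $S'/a=4/\lambda$.

### 3.2. Typical modulations

For $l\ge1$ choose a smooth non-zero function $b_l\ge0$ supported in $(0,2^{-l-1})$, with $\|b_l\|_{C^l}\le2^{-l}$. Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[0,1]$ and supported in $[-1,2]$. For $j\ge2$ and $0\le\nu<2^j$, let $\chi_{j\nu}$ be the $1$-periodization of $\chi(2^j\theta-\nu)$. On each of the two strips $\tau_0\le\tau\le\tau_0+\frac12$, where $\tau_0\in\{0,\frac12\}$, set
$$g(\tau,\theta)=\sum_{l,j,\nu}e^{-j^2}\,\zeta^{\tau_0}_{lj\nu}\;b_l(\tau-\tau_0)\,\chi_{j\nu}\big(\theta-\alpha(\tau-\tau_0)\big). \tag{3.1}$$
The coefficients $\zeta$ are independent and uniform on $[0,1]$. All functions $g$ are non-negative and lie in a bounded subset of $C^\infty(\mathbb T^2)$. They can be made arbitrarily small by decreasing the $b_l$. They do not depend on $\varepsilon$.

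### 3.3. Diffusion of the action

We start at $\tau=0$ and denote by $A_k$ the action at $\tau=k/2$. Let $A^\varepsilon(t)$ be the piecewise linear function with $A^\varepsilon(k\varepsilon^2/2)=A_k$.

**Theorem 3.1.** *Let $r_0\in C^\infty(\mathbb T^2)$ be positive. For almost every $g$ there is a set $E\subset(0,1)$ with $\int_Ed\varepsilon/\varepsilon<\infty$ such that system (2.1) with $r=r_0+g$ has the following property.*

*Let the initial point $(p,q,\theta)$ have any absolutely continuous distribution concentrated in the zone $S_-<A<S_+$. Then, as $\varepsilon\to0$ with $\varepsilon\notin E$, the process $A^\varepsilon$ converges in law in $C[0,\infty)$ to the diffusion with generator (2.3) started from the law of $A_0$.*

Since $F'^2\le C|F-\lambda_\pm|$, we have $D\le C|A-S_\pm|$. Hence
$$\int\frac{dA}{D(A)}\quad\text{diverges at both ends of }(S_-,S_+). \tag{3.2}$$
So the limiting diffusion never reaches $S_\pm$, and no boundary condition is needed. Its semigroup is symmetric, and its only invariant functions are constants. This gives the following statement.

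**Corollary 3.2.** *In the setting of Theorem 3.1, the law of $A^\varepsilon(t)$ converges to $\varrho(A,t)\,dA$, where $\partial_t\varrho=\partial_A(D\,\partial_A\varrho)$. The values $A_k$ are conserved in probability over physical times $o(\varepsilon^{-3})$. As $t\to\infty$, the density $\varrho$ tends to the uniform density on $(S_-,S_+)$.*

**Remark 3.3.** One cannot replace "almost every" by "every". If $r$ does not depend on $\theta$, then under the generality conditions of [11] the stability islands contradict the conclusion. Our proof does not identify an explicit admissible $r$, and it does not treat analytic $r$. We do not know whether the set $E$ can be removed.

## 4. Details on the passage map

We use the notation
$$L=\lceil|\ln\varepsilon|\rceil,\qquad \ell=\varepsilon^{-1/1000}.$$
Throughout, $\varepsilon$ is small, so any fixed power of $L$ is much smaller than any fixed positive power of $\ell$. The letters $c,C$ denote positive constants independent of $\varepsilon$.

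### 4.1. One passage

At the moments $\tau\in\frac12\mathbb Z$ we use the coordinates $z=(\varphi,y)$, where $y=A/\varepsilon$. The flow between such moments preserves the measure $dz=d\varphi\,dy$. Fix a compact interval $I\subset(S_-,S_+)$ and put $\Omega=\{\varepsilon y\in I\}$.

Take $\tau$ as the independent variable. A *passage map* $\mathcal G^s$ is the map over one half-period of $F$ for the Hamiltonian
$$\varepsilon^{-1}\big(r(\tau)+\varepsilon s\,b(\tau)\big)H(p,q,F(\tau)),\qquad 0\le s\le3\ell.$$
Here $r(\tau)\ge c$ ranges over a bounded subset of $C^\infty$. The function $b\ge0$ is fixed, smooth and non-zero. It is supported near the end of the half-period, after the crossing moments of all actions close to $I$. Write $\mathcal G^s=\mathcal R^s\circ\mathcal K$ with $\mathcal K=\mathcal G^0$.

**Proposition 4.1.** *The following holds uniformly in $r$ and in $y_0$ with $\varepsilon y_0\in I$.*

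*(a) The set of $z\in\Omega\cup\mathcal K^{-1}\Omega$ with $|y(\mathcal Kz)-y(z)|>L^5/2$ has measure $O(\varepsilon^K)$ for every $K$.*

*(b) For $|y-y_0|\le2\ell$, the map $(z,s)\mapsto\mathcal R^s(z)$ is $\ell^{-20}$-close in $C^1$ to $(\varphi+\omega s,\,y)$.*

*(c) There are constants $\xi_0,\varphi_0$ with the following property. Set $\xi(z)=\xi_0+\varphi+\beta^-(y-y_0)$. On the set $|y-y_0|\le\ell$, $\langle\xi\rangle\ge1/\ell$, the map $\mathcal K$ is $\ell^{-20}$-close in $C^1$ to*
$$\bar y=y+\kappa f(\xi),\qquad \bar\varphi=\varphi_0+\xi+\beta^+(\bar y-y_0). \tag{4.1}$$

*Here $\kappa$ is given by (2.2) for $A=\varepsilon y_0$, and $\omega,|\kappa|,|\beta^\pm|\in[c,C]$. The signs of $\beta^-$ and $\beta^+$ are those of $H$ before and after the crossing, respectively.*

The form (4.1) is known [11, 12]. We need it for pseudo-phases close to the singularity and together with (a), so we give a proof in Section 10. We call the explicit maps in (b) and (c) the *model*.

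### 4.2. Fine and coarse coefficients

Fix $l$ so large that, in both half-periods, $b_l$ is supported before the crossing moments of all actions close to $I$. Then $\kappa$ and $D$ on $I$ do not depend on the coefficients with this index $l$.

Fix the initial value of $\theta$ and consider $O(\varepsilon^{-2})$ half-periods. During the $k$-th of them, the terms of (3.1) with index $l$ add up to
$$b_l(\tau-k/2)\sum_{j,\nu}e^{-j^2}\zeta^{\tau_0}_{lj\nu}\,\chi_{j\nu}(\theta+k\alpha/2),\qquad \tau_0=k/2 \bmod 1.$$
By the Diophantine condition, half-periods whose numbers differ by less than $c\,2^{j/d}$ involve different coefficients of level $j$. We single out two levels.

The *fine level* is the least $j$ with $2^j\ge\varepsilon^{-2d-5}$. Write its contribution as $\varepsilon\tilde s_kb_l$, and put $\rho=e^{-j^2}/\varepsilon$. All the variables $\tilde s_k$ are independent. They lie in $[0,3\rho]$ and have densities at most $1/\rho$. Moreover,
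$$e^{-CL^2}\le\rho\le\varepsilon .$$
We call all the remaining coefficients the *environment*, and write $\mathsf E$ for the mean over it.

The *coarse level* is $j=\lfloor\sqrt L/2\rfloor$. Consider any $L^C$ consecutive half-periods. Each of them has its own coefficient $\zeta$ of this level with $\chi_{j\nu}(\theta+k\alpha/2)=1$. The variable $e^{-j^2}\zeta/\varepsilon$ is uniform on an interval much longer than $\ell$. Divide this interval into equal parts of length $\ell'\in[\ell,2\ell]$. Condition on the parts containing these variables and on the rest of the environment. What remains random is a term $\varepsilon s_kb_l$ in each half-period, with $s_k$ independent and uniform on $[0,\ell']$. All estimates involving at most $L^C$ consecutive steps are proved under this conditioning.

### 4.3. The Markov chain

Densities are transported by the inverses of the half-period maps. The substitution $(p,\tau)\mapsto(-p,-\tau)$ shows that these inverses are passage maps for $H(-p,q,\lambda)$ and $F(-\tau)$, which satisfy the same assumptions. We therefore number the half-periods backwards. For a fixed environment, the fine coefficients then define a Markov chain $Z_k$ preserving $dz$. Under the conditioning above it reads
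$$X_k=\mathcal K_k(Z_k),\qquad Z_{k+1}=\mathcal R_k^{\,s_k+\tilde s_k}(X_k).$$
By Proposition 4.1, the coefficients of the model satisfy
$$\kappa_k\kappa_{k+1}<0,\qquad c\le|\beta_k|\le C,\quad\text{where }\beta_k=\beta_k^++\beta_{k+1}^- .$$

We write $P_ku(z)$ for the mean of $u(Z_{k+1})$ given $Z_k=z$, and $\operatorname{Var}_z$ for the variance given the initial point $z$. Both are taken over the fine coefficients only. Let $\mu$ be the measure on paths whose initial point is distributed according to $dz$.

A quantity is *negligible*, written "negl", if it is bounded by a function of the environment whose mean is $O(\varepsilon^K)$ for every $K$. A jump of $y$ is *long* if it exceeds $L^5$ in absolute value. We write $\Omega_0=\{\varepsilon y\in I_0\}$, where $I_0$ is any compact interval in the interior of $I$. We enlarge $I_0$ slightly when needed.

**Lemma 4.2.** *Consider $n\le L^C$ consecutive steps. The paths that meet $\Omega_0$ during these steps, and either make a long jump or change $y$ by more than $L^7\sqrt n$, have negligible $\mu$-measure.*

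*Proof.* Paths with a long jump are negligible by Proposition 4.1(a),(b) and the invariance of $dz$. The other paths start in a set of measure $O(1/\varepsilon)$.

Fix the initial point and stop the path at its first long jump. Replace $y(X_k)-y(X_{k-1})$ by zero if its absolute value exceeds $2L^5$. By (4.1) and $\int f=0$, the mean of this increment over $s_{k-1}$ is $O(\ell^{-1/2})$. Azuma's inequality bounds the remaining probability by $Ce^{-cL^4}$. ∎

The *cells* are the sets $C_i=\mathbb T\times[i,i+1)$. A *window* $W$ is a union of consecutive cells, and $|W|$ is their number. Let $\bar u_i$ be the mean of $u$ over $C_i$, and put
$$\operatorname{osc}(u,W)=\min_{c\in\mathbb R}\int_W|u-c|^2dz,\qquad |\nabla u|_W^2=\sum_{C_i\cup C_{i+1}\subset W}\operatorname{osc}(u,C_i\cup C_{i+1}).$$
If $W$ is omitted, the sum is over all cells. For $|W|\ge2$ we have
$$\operatorname{osc}(u,W)\le|\nabla u|_W^2+|W|^2\sum(\bar u_{i+1}-\bar u_i)^2\le C|W|^2|\nabla u|^2_W. \tag{4.2}$$
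Finally, $\|\cdot\|$ is the norm in $L^2(dz)$.

## 5. Proofs: overview

The fine coefficients are independent over the whole time interval, but their effect on one passage is smaller than any power of $\varepsilon$. The coarse coefficients randomize the phase completely, but they recur long before diffusion is visible. The proof combines the two.

1. Different initial values of $\theta$ mostly see different fine coefficients. So the deterministic ensemble has the same statistics as the Markov chain (Section 6).
2. Two trajectories that differ by the fine noise separate within $O(L^3)$ steps. Hence, on average over the coarse coefficients, the loss of $L^2$ norm controls $|\nabla u|^2$ (Section 7).
3. The actual density depends on the coarse coefficients, so item 2 does not apply to it. We use item 2 to prove a gradient estimate valid for *all* solutions simultaneously (Section 8).
4. Over $L^C$ steps the flux through a circle $y=\mathrm{const}$ is close to its mean. Together with item 3, this gives the diffusion equation (Section 9).

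The estimates near the separatrix are independent of the rest and are placed last.

## 6. Approximation lemma and proof of Theorem 3.1

Let $\mathcal J$ be either $I$ or $\mathbb R$. A sequence $(u_k)_{k_1\le k\le k_2}$ is a *solution* if
$$u_k=\mathbf 1_{\mathcal J}(\varepsilon y)\,P_ku_{k+1},\qquad 0\le u_{k_2}\le1,\qquad \int u_{k_2}\,dz\le S_+/\varepsilon .$$
The indices lie in a fixed range of length $O(\varepsilon^{-2})$. The function $u_{k_2}$ may depend on the environment in any way.

**Lemma 6.1 (Approximation lemma).** *Let $V$ be smooth and supported in the interior of $I$. There is a function $\Xi$ of the environment with $\mathsf E\,\Xi=O(L^{-3})$, uniformly in $\theta$, such that every solution satisfies*
$$\Big|\varepsilon\int(u_{k_1}-u_{k_2})V(\varepsilon y)\,dz-\frac{\varepsilon^3}2\sum_{k_1<k\le k_2}\int u_k\,(\mathcal LV)(\varepsilon y)\,dz\Big|\le\Xi .$$

This lemma is proved in Section 9.

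*Proof of Theorem 3.1.* In this proof time runs forwards.

**Step 1. Return to the deterministic system.** Fix $I,\mathcal J,V$ and a time horizon $t_*$. Fix a compactly supported function $0\le\varrho_0(\varphi,A,\theta)\le1$ in the zone of crossings, and continuous functions $0\le w_1,\dots,w_m\le1$ with compact support. Take times $n_1\le\dots\le n_m\le k'\le k''\le2t_*\varepsilon^{-2}$. Let $\mathbf 1_k$ be the indicator of the event that $A_j\in\mathcal J$ for $k'<j\le k$. Consider the integral over initial data
$$\mathcal M=\int\varrho_0\prod_iw_i(A_{n_i})\Big[\mathbf 1_{k''}V(A_{k''})-V(A_{k'})-\frac{\varepsilon^2}2\sum_{k'\le k<k''}\mathbf 1_k\,\mathcal LV(A_k)\Big].$$
We claim that
$$\operatorname{Prob}_g\big(\max|\mathcal M|>1/L\big)=O(L^{-2}), \tag{6.1}$$
where the maximum is over all choices of times.

Fix $\theta$. Transport the density $\varrho_0\prod w_i(A_{n_i})\mathbf 1_k$ to time $k\ge k'$ and average it over the fine coefficients. Area is preserved and the $\tilde s_k$ are independent, so after reversing the numbering we obtain a solution. By Lemma 6.1, the mean of $\mathcal M$ over the fine coefficients is at most $\int\Xi\,d\theta$ in absolute value. This exceeds $1/(2L)$ with probability $O(L^{-2})$.

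Recall McDiarmid's inequality [22]. Suppose a function of independent variables changes by at most $c_i$ when its $i$-th argument changes. Then it deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/\sum c_i^2)$.

There are $2^{j+1}$ fine coefficients, where $j$ is the fine level. Each affects the bounded integrand of $\mathcal M$ only for $\theta$ in a set of measure $O(\varepsilon^{-2}2^{-j})$. Thus $\sum c_i^2\le C\varepsilon^{-4}2^{-j}\le\varepsilon$. The number of choices of times is polynomial in $1/\varepsilon$, so (6.1) follows.

**Step 2. The set $E$.** The integral $\int_0^1L^{-2}d\varepsilon/\varepsilon$ converges. By (6.1) and Fubini's theorem, for almost every $g$ the set of $\varepsilon$ with $\max|\mathcal M|>1/L$ has finite measure $d\varepsilon/\varepsilon$.

Apply this to a countable dense family of data $I,\mathcal J,V,t_*,\varrho_0,w_i$, and let $E_1,E_2,\dots$ be the resulting sets. Put $E=\bigcup_i\big(E_i\cap(0,\varepsilon_i)\big)$, with $\varepsilon_i$ so small that the $i$-th set has measure below $2^{-i}$. From now on $\varepsilon\to0$ outside $E$. By approximation,
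$$\max|\mathcal M|\to0 \tag{6.2}$$
for all data in which $I$ has rational ends. By approximation in $L^1$, it suffices to prove the theorem for initial densities proportional to such $\varrho_0$.

**Step 3. Finite-dimensional distributions.** Take $\mathcal J=\mathbb R$ and $n_i=\lfloor2t_i\varepsilon^{-2}\rfloor$. For $t\ge t_m$, consider the distribution of $A_{\lfloor2t\varepsilon^{-2}\rfloor}$ under the weight $\varrho_0\prod w_i(A_{n_i})$. Its density is at most $1$. By (6.2), these densities have weak limits along subsequences, simultaneously for all $t$. Each limit is a bounded, weakly continuous solution of $\partial_t\varrho=\mathcal L\varrho$ on $(S_-,S_+)$.

Such a solution is determined by its initial value. Indeed, the Laplace transform $w$ of the difference of two solutions is bounded and satisfies $(Dw')'=xw$, where $x>0$. So $Dw'$ has limits at $S_\pm$. They vanish by (3.2), since $w$ is bounded. Multiplying the equation by $w$ and integrating gives $w=0$.

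The limit is therefore given by the semigroup $e^{t\mathcal L}$. Induction on $m$ yields convergence of the finite-dimensional distributions. No mass is lost, because the limiting diffusion stays in $(S_-,S_+)$.

**Step 4. Tightness.** Now take $\mathcal J=I$. Let $V_0$ be a smooth compactly supported function with values in $[0,1]$, equal to $1$ near zero. Put $V=V_0(\delta\int^A dA/D)$. By (3.2), $V$ has compact support, and we choose $I$ around it. For small $\delta$ we have $V=1$ on the support of $\varrho_0$ and $\|\mathcal LV\|_{L^1}\le C\delta$. By (6.2), the mass of trajectories that leave $I$ before time $t_*$ is at most $C\delta t_*+o(1)$.

Next cover this compact interval by finitely many short intervals $J$ with rational ends. Write $nJ$ for the concentric interval $n$ times as long. Take $w=1$ on $J$, supported in $2J$. Take $0\le V\le1$ equal to $1$ on $3J$ and supported inside $4J$. Apply (6.2) with $\mathcal J=4J$ and the weight $w(A_{k'})$, and use Step 3.

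It follows that the mass of trajectories which are in $J$ at a given moment and leave $4J$ within time $\delta'$ has upper limit at most
$$\int_0^{\delta'}\!\!\int w\;e^{t\mathcal L}|\mathcal LV|\,dA\,dt=o(\delta').$$
The last equality holds because $w\,\mathcal LV=0$. Summing over $J$ and over the moments $0,\delta',2\delta',\dots\le t_*$ gives the modulus of continuity criterion for tightness. ∎

## 7. Separation lemma

The *killed chain* is the chain stopped at its first long jump. After this jump all functions are assigned the value zero.

**Lemma 7.1 (Separation lemma).** *There is $n_0=O(L^3)$ with the following property. Consider $n_0$ consecutive steps, numbered from zero, and a bounded function $u$ independent of $s_0,\dots,s_{n_0-1}$. Then for $C_i\subset\Omega_0$,*
$$\operatorname{osc}(u,C_i\cup C_{i+1})\le C\,\mathsf E\int_{|y-i|\le L^9}\operatorname{Var}_zu(Z_{n_0})\,dz, \tag{7.1}$$
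*where the mean is over these $s_k$. The same holds for the killed chain.*

*Proof.* We use the model with $y_0=i$. Start two copies $Z,Z'$ of the chain at the same point. Give them independent values $\tilde s_0,\tilde s_0'$ and the same $\tilde s_k$ for $k\ge1$. The mean of $|u(Z_{n_0})-u(Z'_{n_0})|^2$ over the fine coefficients is at most $4\operatorname{Var}_zu(Z_{n_0})$. We bound it from below.

**Step 1. The recursion.** For $k\ge1$, let $\xi^{(k)}$ be the function $\xi$ of Proposition 4.1 for $\mathcal K_k$. Put
$$\xi_k=\xi^{(k)}(X_{k-1})+\omega_{k-1}(s_{k-1}+\tilde s_{k-1}),\qquad y_k=y(X_{k-1}),$$
and define $\xi_k',y_k'$ likewise. Set $\Delta_k=\xi_k'-\xi_k\in\mathbb T$ and $\eta_k=y_k'-y_k$. Thus $\Delta_1=\omega_0(\tilde s_0'-\tilde s_0)$ and $\eta_1=0$.

Let $\mathsf E_k$ denote the conditional mean given the initial point, the fine coefficients and $s_0,\dots,s_{k-2}$. These data determine $\Delta_k,\eta_k,y_k$.

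We discard the pair at the start if the first jump is long or if $\langle\Delta_1\rangle<\rho/\ell$. We discard it at step $k$ in any of the following cases:

- $s_{k-1}$ lies in the last, incomplete period of length $1/\omega_{k-1}$ of $[0,\ell']$;
- $\langle\xi_k\rangle$ or $\langle\xi_k'\rangle$ is less than $3/\ell$;
- $\langle\Delta_{k+1}\rangle<\ell^{-3}\max_{j\le k}\langle\Delta_j\rangle$.

The first two cases have conditional probability $O(1/\ell)$. Outside the first case, $\xi_k$ is conditionally uniform. If the pair has survived up to step $k$ and the first two cases do not occur, then
$$\begin{aligned}\eta_{k+1}&=\eta_k+\kappa_k\big[f(\xi_k+\Delta_k)-f(\xi_k)\big]+O(\ell^{-8}\langle\Delta_k\rangle),\\ \Delta_{k+1}&=\Delta_k+\beta_k\eta_{k+1}+O(\ell^{-8}\langle\Delta_k\rangle).\end{aligned} \tag{7.2}$$

To check the error terms, note that the map $(X_{k-1},s)\mapsto X_k$ is $\ell^{-15}$-close in $C^1$ to the model where $\langle\xi_k\rangle\ge2/\ell$. Use the mean value theorem if $\langle\Delta_k\rangle+|\eta_k|\le\ell^{-2}$, and the $C^0$ bound otherwise. In both cases the errors are $O(\ell^{-13})(\langle\Delta_k\rangle+|\eta_k|)$. The square bracket in (7.2) is $O(\ell\langle\Delta_k\rangle)$. By summation and the third discarding rule, $|\eta_k|\le Ck\ell^4\langle\Delta_k\rangle$. This gives (7.2).

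**Step 2. One step.** For uniform $\xi$, the variable $\cot\pi\xi$ has the standard Cauchy law. Hence
$$x=f(\xi+\Delta)-f(\xi)=-\ln|\cos\pi\Delta+\sin\pi\Delta\cot\pi\xi|$$
has density
$$\frac{|\sin\pi\Delta|\cosh x}{\pi(\sinh^2x+\sin^2\pi\Delta)}.$$
This density is unimodal and at most $C/\langle\Delta\rangle$. So the density of $\beta_k\kappa_kx$ modulo $1$ is also at most $C/\langle\Delta\rangle$. By (7.2), outside the first two discarding cases,
$$\operatorname{Prob}_k\big(\langle\Delta_{k+1}\rangle\le\delta\langle\Delta_k\rangle\big)\le C\delta\qquad\text{for }\delta\ge\ell^{-3}. \tag{7.3}$$
In particular, $(\langle\Delta_k\rangle/\langle\Delta_{k+1}\rangle)^{1/2}$ has bounded conditional mean on surviving pairs.

**Step 3. The linearized recursion.** Let $\mathsf c_j$ be independent standard Cauchy variables, and let $e_j$ be arbitrary real numbers. Consider
$$\hat\eta_{j+1}=\hat\eta_j+\pi|\kappa_j|\mathsf c_j\hat\Delta_j,\qquad \hat\Delta_{j+1}=\hat\Delta_j+\beta_j\hat\eta_{j+1}+e_j,\qquad \hat\eta_0=0,\quad\hat\Delta_0=1. \tag{7.4}$$
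We claim that there are $m$ and $\gamma\in(0,\frac14)$, independent of the coefficients, such that the mean of $|\hat\Delta_m|^{-2\gamma}$ is at most $1-\gamma$.

We have $\hat\Delta_m=Q_0+\pi|\kappa_0|\mathsf c_0Q$, where $Q_0$ and $Q$ do not depend on $\mathsf c_0$. Here $Q$ is the value $\hat\Delta_m$ for the recursion with $e_j=0$ started from $\hat\eta_1=1$, $\hat\Delta_1=\beta_0$. The Cauchy density is symmetric and unimodal, so the mean can only increase if $Q_0$ is replaced by zero.

The variable $|\pi\kappa_0\mathsf c_0Q|$ has moments of orders $\pm\frac12$ bounded in terms of $m$. For the negative moment, integrate over one Cauchy variable at a time. It is therefore enough to show that the mean of $\ln|Q|$ tends to infinity with $m$, uniformly in the coefficients. The claim then follows from Taylor's formula in $\gamma$.

The polynomial $Q$ is affine in each $\mathsf c_j$. The Cauchy law is the harmonic measure of the upper half-plane seen from $\mathrm i$. By subharmonicity in each variable, the mean of $\ln|Q|$ is at least its value at $\mathsf c_j=\mathrm i$ for all $j$. For this complex solution,
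$$\pi\sum_{n=1}^j|\kappa_n||\hat\Delta_n|^2=\operatorname{Im}\big(\hat\eta_{j+1}\overline{\hat\Delta_j}\big)=\beta_j^{-1}\operatorname{Im}\big(\hat\Delta_{j+1}\overline{\hat\Delta_j}\big).$$
Hence $|\hat\Delta_{j+1}|^2\ge c\sum_{n=1}^j|\hat\Delta_n|^2$. So the solution grows exponentially, and the claim is proved.

**Step 4. Repulsion.** Let $U_k=\langle\Delta_k\rangle^{-\gamma}$ for surviving pairs and $U_k=0$ for discarded ones. With $\vartheta=1-\gamma/2$, we claim that
$$\mathsf E_kU_{k+m}^2\le\vartheta U_k^2+C. \tag{7.5}$$
By Step 2, it suffices to show that $\limsup\mathsf E_kU^2_{k+m}/U_k^2\le1-\gamma$ along any sequence of surviving states with $\varepsilon\to0$ and $\Delta_k\to0$. Step 2 also shows that these ratios are uniformly integrable.

Represent points of $\mathbb T$ in $[-\frac12,\frac12)$. Pass to a subsequence along which the coefficients converge and
$$(\beta_{k+j}\eta_k\bmod1)/\Delta_k\to e_j\in[-\infty,\infty],\qquad 0\le j<m.$$
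If all $e_j$ are finite, then on surviving pairs $\Delta_{k+j}/\Delta_k$ converges to the solution of (7.4), since $f'=-\pi\cot\pi\xi$. Step 3 then gives the bound.

Otherwise take the first infinite $e_j$. On surviving pairs, $\langle\Delta_{k+j+1}\rangle/\langle\Delta_k\rangle\to\infty$ in probability. By (7.3) the same holds at time $k+m$, so the upper limit is zero. This proves (7.5).

**Step 5. Separated pairs reach every cell.** Put $n=1+mL^3$. By (7.5) and Step 2, $\mathsf E_jU_k^2\le CU_j^2$ for $j\le k\le n$. So a pair survives with $\langle\Delta_k\rangle<\ell^{-2}\langle\Delta_j\rangle$ with probability $O(\ell^{-4\gamma})$. Together with (7.3) for $\delta=1/\ell$, this bounds the total probability of the third discarding case by $Cn^2\ell^{-4\gamma}$.

Let the initial point range over $|y-i|\le L^9$ with measure $dz$. The total mass of discarded pairs then tends to zero.

Let $w(y)=e^{-c_0|y-i|}$. The function $f$ has an exponential moment. So for small $c_0$ the conditional mean of $w(y_{k+m})^2$ on surviving pairs is at most $\vartheta^{-1/2}w(y_k)^2$. By (7.5) and the Cauchy–Schwarz inequality,
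$$\mathsf E_k\,w(y_{k+m})U_{k+m}\le w(y_k)\big(\vartheta^{1/4}U_k+C\big).$$
The integral of $w(y_k)$ is bounded, since $dz$ is invariant. Also $U_1\le e^{CL^2}$. Iterating, we find that the integral of $w(y_n)U_n$ is bounded.

By invariance and Lemma 4.2, the pairs with $y_n\in[i,i+1)$ have mass $1-o(1)$. Hence there is a constant $\delta>0$ such that the surviving pairs with
$$y_n\in[i,i+1),\qquad\langle\Delta_n\rangle\ge\delta \tag{7.6}$$
have mass at least $\frac12$.

**Step 6. A separated pair spreads.** Put $n_0=n+6$. It remains to show that each pair satisfying (7.6) has
$$\mathsf E_n|u(Z_{n_0})-u(Z'_{n_0})|^2\ge c\operatorname{osc}(u,C_i\cup C_{i+1}). \tag{7.7}$$

We first show that, in the model, the map $(s_{n-1},\dots,s_{n+2})\mapsto(Z_{n+3},Z'_{n+3})$ is non-degenerate at some point. In this computation we write $1,2,3,4$ for the indices $n,\dots,n+3$. As independent variables we may take $\xi_1,\xi_2,\xi_3$ and the final angle of $Z$. The final difference of angles is $\Delta_3+\beta_3^+\eta_4$. So we must show that $(\xi_1,\xi_2,\xi_3)\mapsto(\Delta_3,\eta_4,y_4)$ is non-degenerate somewhere.

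Put
$$c_j=\kappa_jf'(\xi_j),\qquad d_j=\kappa_j\big[f'(\xi_j+\Delta_j)-f'(\xi_j)\big].$$
The function $f'$ is injective on $\mathbb T\setminus\{0\}$, so $d_j\ne0$ when $\Delta_j\ne0$. We can therefore choose non-singular $\xi_1,\xi_2$ with $\Delta_2,\Delta_3\ne0$. The map $(\xi_1,\xi_2)\mapsto(\Delta_3,\eta_3)$ has Jacobian $\beta_1d_1d_2\neq0$.

In the coordinates $(\Delta_3,\eta_3,\xi_3)$, the remaining Jacobian is $c_3-d_3\,\partial y_3/\partial\eta_3$, and $y_3$ does not depend on $\xi_3$. The ratio $c_3/d_3$ tends to $-1$ as $\xi_3\to0$ and to $0$ as $\xi_3\to-\Delta_3$. So this Jacobian is non-zero for some $\xi_3$.

Up to translations, the model map depends only on its coefficients, on $\Delta_1$, and on $\beta_1\eta_1,\beta_2\eta_1$ modulo $1$. These parameters range over a compact set, so the non-degeneracy is uniform. It persists for the exact map by $C^1$-closeness.

Condition on the complete periods containing the four variables $s_k$. The law of $(Z_{n+3},Z_{n+3}')$ then dominates $c\,dz\,dz'$ on a product of two discs $\mathcal B\times\mathcal B'$ of radius $c$. Passing to a smaller disc, we may assume that $\langle\xi^{(n+3)}\rangle\ge c$ on $\mathcal B$.

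Now take any $z_*\in C_i\cup C_{i+1}$. The range of $f$ is $[-\ln2,\infty)$ and $\kappa_{n+4}\kappa_{n+5}<0$. So $s_{n+3}$ and $s_{n+4}$ can produce any prescribed bounded change of $y$, with phases bounded away from the singularity. Then $s_{n+5}$ adjusts the angle. Thus, with probability at least $c$, the image of $\mathcal B$ under the last three steps contains the disc of radius $c$ about $z_*$.

For each fixed $z'\in\mathcal B'$, the value $u(Z'_{n_0})$ does not depend on $z\in\mathcal B$. This is true even if the second copy is killed. Hence the left side of (7.7) bounds a constant multiple of the oscillation of $u$ on this disc. A bounded number of overlapping discs cover $C_i\cup C_{i+1}$, and (7.7) follows. ∎

## 8. Regularity lemma

**Lemma 8.1 (Regularity lemma).** *There is $C_1$ such that every solution satisfies*
$$\sum_{k_1\le k\le k_2-L^{C_1}}|\nabla u_k|_{\Omega_0}^2\le L^{C_1}/\varepsilon+\mathrm{negl}.$$
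*The negligible term does not depend on the solution.*

*Proof.* Put $\mathcal D_k(W)=\int_W\operatorname{Var}_zu_{k+1}(Z_{k+1})\,dz$, where $Z_k=z$. The integral over the whole space is at most $\|u_{k+1}\|^2-\|u_k\|^2$. Hence
$$\sum_k\mathcal D_k(\Omega)\le C/\varepsilon. \tag{8.1}$$
Over $L^C$ steps, the factor $\mathbf 1_{\mathcal J}$ changes $u_k$ on $\Omega_0$ only negligibly, by Lemma 4.2. We ignore it in the local estimates below.

Set
$$B=L^{160},\qquad J=L^{13}B^2,\qquad n=L^2+2Jn_0,\qquad R=L^{16}B\ge L^7\sqrt n.$$
Consider a block of $n$ steps, from time $k$ to time $k+n$.

**Step 1. A bounded transition density.** Consider the killed chain during the last $L^2$ steps of the block. Call a step $j$ successful if
$$\xi^{(j)}(X_{j-1})+\omega_{j-1}s_{j-1}\in[\tfrac18,\tfrac14]\pmod 1.$$
Given the past, this has probability at least $\frac19$ over $s_{j-1}$. So the paths with no success are negligible.

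Success at step $j$ does not depend on $\tilde s_{j-1},\tilde s_j$. On this event, the map $(\tilde s_{j-1},\tilde s_j)\mapsto Z_{j+1}$ is $C^1$-close to an affine map with bounded linear part and determinant $\pm\omega_{j-1}\omega_j\kappa_jf'$. This determinant is bounded away from zero. Hence $Z_{j+1}$ has density at most $C\rho^{-2}$, and the later steps preserve this bound.

Summing over the first successful step, we see that the surviving paths with a success have a transition density $p_0(z,z')\le e^{CL^2}$. By invariance, $\int p_0(z,z')\,dz\le1$.

**Step 2. Smoothing.** Prepend to these paths $j$ groups of $n_0$ steps of the killed chain, and let $p_j(z,z')$ be the resulting density. Fix $z'\in\Omega_0$ and regard $p_j$ as a function of $z$. It is supported within distance $nL^5$ of $z'$, has integral at most $1$, and does not depend on the earlier variables $s$.

Put $a_j=\mathsf E\|p_j\|^2$. The decrease $\|p_j\|^2-\|p_{j+1}\|^2$ is at least the integral of the variance in Lemma 7.1. Summing (7.1) over $i$ gives
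$$a_j-a_{j+1}\ge L^{-10}\,\mathsf E|\nabla p_j|^2 .$$
Dividing the cylinder into windows of $B$ cells and using (4.2), we also get
$$\|p_j\|^2\le CB^2|\nabla p_j|^2+1/B .$$
Therefore $a_{j+1}-1/B\le(1-cL^{-10}B^{-2})(a_j-1/B)$, which gives $a_J\le2/B$. It follows that
$$\frac1J\sum_{J\le j<2J}\mathsf E|\nabla p_j|^2\le\frac{2L^{10}}{JB}\le B^{-3}. \tag{8.2}$$

**Step 3. One block.** Let $W$ be a window. Let $W^+$ and $W^{++}$ be its enlargements by $R$ and $2R$ on each side, and assume $|W^{++}|\le L^{19}B$. Jensen's inequality, invariance of $dz$ and Lemma 4.2 give
$$\operatorname{osc}(u_k,W)\le\operatorname{osc}(u_{k'},W^+)+\mathrm{negl},\qquad k\le k'\le k+n. \tag{8.3}$$
We claim that there is an event of probability at least $\frac12$, depending only on the variables $s$ of the block, on which all solutions satisfy
$$\operatorname{osc}(u_k,W)\le\tfrac12\operatorname{osc}(u_{k+n},W^{++})+L^C\sum_{k\le j<k+n}\mathcal D_j(W^{++})+\mathrm{negl}. \tag{8.4}$$

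Integrate (8.2) over $z'\in W^{++}$ and select one index $j$. This gives a time $k'$ in the block, and a density $p=p_j$ from time $k'$ to time $k+n$, such that with probability at least $\frac34$,
$$\int_{W^{++}}|\nabla p(\cdot,z')|^2dz'\le\delta_1:=4L^{19}B^{-2}. \tag{8.5}$$
The missing mass $\int_{W^+}\big(1-\int_{W^{++}}p\,dz'\big)dz$ is negligible. Our event is that (8.5) holds and that this mass is at most $\varepsilon$.

Write $u=u_{k'}$ and $\mathcal O=\operatorname{osc}(u_{k+n},W^{++})$. Subtract from $u_{k+n}$ its mean over $W^{++}$ and integrate against $p$. By (8.5) and the Cauchy–Schwarz inequality,
$$|\nabla u|_{W^+}^2\le2\delta_1\mathcal O+\mathrm{negl}. \tag{8.6}$$
Inserting this directly into (4.2) is not enough, because $\delta_1|W^+|^2$ need not be small. We gain another factor by using positivity.

Let $\pi_i$ be the law of $Z_{k+n}$ when $Z_{k'}$ is uniform on $C_i\subset W^+$. By (8.5), the total variation distance between $\pi_i$ and $\pi_{i+1}$ is at most
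$$\delta_2:=CL^{19}B^{-1/2}<\tfrac12.$$
Under $\pi_i$, the function $u_{k+n}$ has mean $\bar u_i$ and variance
$$v_i=\int_{C_i}\operatorname{Var}_zu_{k+n}(Z_{k+n})\,dz+\operatorname{osc}(u,C_i).$$
Integrate $u_{k+n}-\frac12(\bar u_i+\bar u_{i+1})$ against $\pi_{i+1}-\pi_i$. The Cauchy–Schwarz inequality gives
$$(\bar u_{i+1}-\bar u_i)^2\le2\delta_2\big[v_i+v_{i+1}+\tfrac12(\bar u_{i+1}-\bar u_i)^2\big].$$
Hence $(\bar u_{i+1}-\bar u_i)^2\le4\delta_2(v_i+v_{i+1})$.

The process $u_j(Z_j)$, stopped on leaving $W^{++}$, is a martingale. So
$$\sum_iv_i\le\sum_j\mathcal D_j(W^{++})+|\nabla u|^2_{W^+}+\mathrm{negl}.$$
Now (4.2) and (8.6) give
$$\operatorname{osc}(u,W^+)\le C\big(\delta_1+|W^+|^2\delta_1\delta_2\big)\mathcal O+L^C\sum_j\mathcal D_j(W^{++})+\mathrm{negl}.$$
The coefficient of $\mathcal O$ is $O(L^{76}B^{-1/2})=O(L^{-4})$. Together with (8.3), this proves (8.4).

**Step 4. Iteration.** Start from $W=C_i\cup C_{i+1}$ and use $L^2$ consecutive blocks, enlarging the window each time. The last window $\widehat W$ has at most $L^{19}B$ cells. Apply (8.4) in the blocks where its event occurs, and (8.3) in the others.

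These events are independent. So the product of the factors $\frac12$ has mean at most $(3/4)^{L^2}$, which is negligible. Since $0\le u_j\le1$, we obtain
$$\operatorname{osc}(u_k,C_i\cup C_{i+1})\le L^C\sum_{k\le j<k+L^2n}\mathcal D_j(\widehat W)+\mathrm{negl}.$$
It remains to sum over $i$ and $k$ and to use (8.1). ∎

## 9. Flux lemma and proof of the approximation lemma

In this section $n=L^{C_2}\ge n_0$, with an integer $C_2$ to be chosen, and $R=\lceil2L^7\sqrt n\rceil$. Write $Y_j=y(Z_j)$. We omit the negligible set of paths of Lemma 4.2. For a given integer $i$, let $\mathbf 1_j$ now denote the indicator of $Y_j\ge i$, and set
$$\Psi_{k,i}=\int(Y_k-i)(\mathbf 1_{k+n}-\mathbf 1_k)\,d\mu .$$

**Lemma 9.1 (Flux lemma).** *For $C_i\subset\Omega_0$,*
$$\mathsf E\,\big|\Psi_{k,i}+\tfrac n2D(\varepsilon i)\big|^2\le CL^{23}n .$$

*Proof.* We use the model with $y_0=i$ and the identity
$$(Y_k-i)(\mathbf 1_{k+n}-\mathbf 1_k)=\sum_{j=k}^{k+n-1}\Big[(Y_j-i)(\mathbf 1_{j+1}-\mathbf 1_j)-(Y_{j+1}-Y_j)(\mathbf 1_{k+n}-\mathbf 1_{j+1})\Big].$$
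Only paths within distance $R$ of the level $i$ contribute. In this region the set $\langle\xi\rangle<2/\ell$ has measure $O(R/\ell)$. So replacing step $j$ by the model changes the integral of the $j$-th term by $O(\ell^{-1/3})$, apart from a negligible error.

In the coordinates $(\xi,y)$, the first term integrates to $-\frac12\kappa_j^2\int f^2=-\pi^2\kappa_j^2/24$. Birkhoff sums of a smooth function over a Diophantine rotation differ from their means by $O(1)$. Hence these terms add up to $-\frac n2D(\varepsilon i)+O(1)$.

For the second term, let $w_j(z)$ be the probability that $Y_{k+n}\ge i$ given $Z_j=z$. Use (4.1) to express the pseudo-phase through $Z_{j+1}$. Up to sign, the integral of this term becomes
$$m_j=\kappa_j\int_{|y-i|\le R}\big(w_{j+1}-\mathbf 1_{y\ge i}\big)\,f(\varphi-\beta_j^+y-\omega_js_j+\mathrm{const})\,dz .$$
The function $w_{j+1}$ depends only on the variables $s$ after $s_j$. So the mean of $m_j$ over $s_j$ is $O(R/\ell)$. Up to this error, the $m_j$ are martingale differences in reverse order.

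The last factor in $m_j$ has mean zero on each cell. Therefore $m_j^2\le CR|\nabla w_{j+1}|^2_W$, where $W=\{|y-i|\le R\}$.

Apply Lemma 7.1 to $w_{j+1}$ and to the preceding $n_0$ steps, and sum over cells and over $j$. The process $w_j(Z_j)$ is a martingale ending in an indicator. So its one-step variances, integrated and summed from time $k-n_0$ on, equal
$$\int w_{k-n_0}(1-w_{k-n_0})\,dz\le CR+\mathrm{negl}.$$
Each one-step variance is counted for at most $n_0$ values of $j$.

To keep track of the sum over cells, note that the proof of Lemma 7.1 uses, for the cell $C_i$, only the pairs satisfying (7.6). These sets of pairs are disjoint for different $i$. So the sum of the left sides of (7.1) is at most $C\,\mathsf E\int\operatorname{Var}_zu(Z_{n_0})\,dz$. Thus
$$\sum_j\mathsf E|\nabla w_{j+1}|^2_W\le Cn_0R .$$
We conclude that $\mathsf E(\sum m_j)^2\le Cn_0R^2+o(1)\le CL^{23}n$. ∎

*Proof of Lemma 6.1.* Put $v(y)=V(\varepsilon y)$, and choose $I_0$ containing a neighbourhood of the support of $V$. Let $F_k(z)$ be the conditional mean, under $\mu$, of $v(Y_k)-v(Y_{k+n})$ given $Z_{k+n}=z$. Write $u=u_{k+n}$. Then
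$$\int(u_k-u_{k+n})\,v\,dz=\int F_k\,u\,dz+\mathrm{negl},\qquad \|F_k\|^2\le C\varepsilon R^2+\mathrm{negl}.$$
Replacing $u$ by its cell means costs at most $\|F_k\|\,|\nabla u|_{\Omega_0}+\mathrm{negl}$. Summation by parts then gives the expression
$$\sum_i(\bar u_i-\bar u_{i-1})\int_{y\ge i}F_k\,dz .$$

Area is preserved, so $\int(\mathbf 1_{k+n}-\mathbf 1_k)\,d\mu=0$. Expanding $v$ at $i$, we get
$$\int_{y\ge i}F_k\,dz=\int v(Y_k)(\mathbf 1_{k+n}-\mathbf 1_k)\,d\mu=v'(i)\Psi_{k,i}+O(\varepsilon^2R^3)+\mathrm{negl}.$$
Replace $\Psi_{k,i}$ by $-\frac n2D(\varepsilon i)$ and sum by parts again. This yields
$$\Big|\int(u_k-u_{k+n})v\,dz-\frac{n\varepsilon^2}2\int u_{k+n}(\mathcal LV)(\varepsilon y)\,dz\Big|\le\Gamma_k|\nabla u_{k+n}|_{\Omega_0}+Cn\varepsilon^2+\mathrm{negl}, \tag{9.1}$$
where
$$\Gamma_k^2=C\varepsilon R^2+C\varepsilon^2\sum_{C_i\subset\Omega_0}\big|\Psi_{k,i}+\tfrac n2D(\varepsilon i)\big|^2 .$$
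The quantity $\Gamma_k$ does not depend on the solution. By Lemma 9.1, $\mathsf E\Gamma_k^2\le C\varepsilon L^{23}n$.

Multiply (9.1) by $\varepsilon/n$ and sum over $k_1\le k\le k_2-n-L^{C_1}$. One step changes $\int u_kv\,dz$ by at most $CL^5+\mathrm{negl}$. So the expressions inside the absolute value add up to the expression in Lemma 6.1, with error $O(\varepsilon L^C)+\mathrm{negl}$. This also covers the case of an empty sum.

By the Cauchy–Schwarz inequality and Lemma 8.1, the right sides add up to at most
$$\frac\varepsilon n\Big(\sum_{\text{all }k}\Gamma_k^2\Big)^{1/2}\big(L^{C_1}/\varepsilon+\mathrm{negl}\big)^{1/2}+C\varepsilon+\mathrm{negl}.$$
There are $O(\varepsilon^{-2})$ values of $k$, so the mean of this bound is $O\big((L^{C_1+23}/n)^{1/2}\big)$. Take $C_2\ge C_1+29$. ∎

## 10. Estimates for the passage map

Here we prove Proposition 4.1. The letters $u,P,Q,W,X,Y$ have a new meaning in this section.

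### 10.1. Far from the separatrix

Let $\tau_-<\tau_+$ be the ends of the half-period, and define $\tau_*(A)$ by $S(F(\tau_*))=A$. Put $\tilde r=r+\varepsilon sb$. Regard $T$ as a function of $(A,\tau)$, and introduce the adiabatic phase
$$\psi(A,\tau)=\int_{\tau_*(A)}^\tau\frac{\tilde r(\tau')}{T(A,\tau')}\,d\tau' .$$

Take a smooth section transversal to the closed curves. For $|H|\ge c$, the return map is smooth in $(H,\tau,\varepsilon s,\varepsilon)$. It equals $\mathrm{id}+\varepsilon Y+O(\varepsilon^2)$, where
$$Y=\tilde r^{-1}\big(A_H\,\partial_\tau-A_\tau\,\partial_H\big). \tag{10.1}$$
Here $A$ is regarded as a function of $(H,\tau)$. We have $YA=0$ and $Y\psi=1$.

Thus $O(1/\varepsilon)$ returns change $A$ by $O(\varepsilon)$. In the variables $(\psi,A,\varepsilon s)$, the derivative of their composition is $\mathrm{Id}+O(\varepsilon)$. A change of section satisfies the same estimates.

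Count $\varphi$ from the section. Since $F'(\tau_\pm)=0$, the trajectory through $(\varphi,y)$ at $\tau=\tau_\pm$ last crossed the section with
$$A/\varepsilon=y+O(\varepsilon),\qquad -\psi/\varepsilon=\varphi-\varepsilon^{-1}\psi(\varepsilon y,\tau_\pm)+O(\varepsilon). \tag{10.2}$$
These estimates hold in $C^1$ with respect to $(\varphi,y,s)$. At $A=\varepsilon y_0$ and $s=0$, define
$$\beta^\pm=\pm\,\partial_A\psi(A,\tau_\pm),\qquad \omega=\int\frac bT\,d\tau .$$

Formula (10.4) below shows that $\psi(A,\tau_\pm)$ is smooth in $A$. The quantity $\pm\psi(A,\tau_\pm)$ is the integral of $r/T$ over the part of the half-period spent on one side of the separatrix. Extend the integrand by zero to the other side. By the assumption on $\partial T/\partial h$, it is non-decreasing in $A$ for the side $H>0$ and non-increasing for the side $H<0$. Its derivative is bounded away from zero near $\tau_\pm$. This gives the signs and bounds for $\beta^\pm$.

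The map $\mathcal R^s$ is obtained by going backwards through the support of $b$ with parameter $0$ and then forwards with parameter $s$. This happens far from the separatrix. By the estimates above, its derivative differs from that of $(\varphi+\omega s,y)$ by $O(\varepsilon\ell)$. Since $\mathcal R^0=\mathrm{id}$, part (b) follows. From now on $s=0$.

### 10.2. The return map near the separatrix

By Moser's theorem [23], near the saddle there are analytic canonical coordinates $(x_1,x_2)$ in which $H$ depends only on $u=x_1x_2$ and $\lambda$. We use its version with a parameter, as in [7].

In these coordinates $\iota$ preserves area and $u$, and its linear part is $-\mathrm{Id}$. So it has the form $-(x_1e^{c(u)},x_2e^{-c(u)})$. Since $\iota$ is an involution, $c=0$.

The chart depends on $\tau$, which adds to $rH$ an even analytic term of order $\varepsilon$. The homological equation for this term is solved by dividing the coefficient of $x_1^ix_2^j$, $i\neq j$, by $i-j$ and the resulting series by $r\,\partial_uH$. After $N$ such steps, all commuting with $\iota$, the Hamiltonian becomes
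$$\varepsilon^{-1}\big[\mathcal H(u,\tau,\varepsilon)+O(\varepsilon^N)\big],\qquad \mathcal H|_{\varepsilon=0}=rH,\qquad\mathcal H_u>0.$$

Fix $K\ge2$ and consider trajectories entering the chart with $|u|\ge\varepsilon^K$. They pass the saddle in fast time $O(KL)$, during which errors grow by at most $\varepsilon^{-CK}$. For large $N$ the remainder changes the map of this passage by $O(\varepsilon^{K+10})$ in $C^1$. This is absorbed by the errors below, and we omit it.

Put $\sigma=\int^\tau\mathcal H_u(u,\tau',\varepsilon)\,d\tau'$. Between the sections $x_2=\delta$ and $|x_1|=\delta$, the value of $u$ is constant and $\sigma$ increases by $\varepsilon\ln(\delta^2/|u|)$. The two exit sections are identified by $\iota$. The map from the exit back to $x_2=\delta$ is smooth in $(u,\sigma,\varepsilon)$ and is the identity for $\varepsilon=0$. So for small $|u|$ the return map is
$$P(u,\sigma)=Q(u,\,\sigma-\varepsilon\ln|u|),\qquad Q=\mathrm{id}+\varepsilon X+O(\varepsilon^2), \tag{10.3}$$
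with $Q$ and $X$ smooth.

We regard $A$, $\psi$ and $Y$ as functions of $(u,\sigma)$ through the chart at $\varepsilon=0$. At a fixed distance from the separatrix, where we match with Section 10.1, this introduces an error $O(\varepsilon)$ in $C^1$.

In this chart $du\wedge d\sigma=r\,dH\wedge d\tau$. Comparing (10.1) and (10.3), we get
$$Y=(-A_\sigma,A_u)=X+(0,-\ln|u|).$$
Hence $W=A-u+u\ln|u|$ is smooth across $u=0$. On $u=0$ we have $A=S(F(\tau))$ and $\mathcal H_u=ra$, so $W_\sigma=\kappa\ne0$ there.

Write $1/W_\sigma=\Gamma(u,W)$ with $\Gamma$ smooth. Since $Y\psi=1$ and $\psi=0$ at $u=0$,
$$\psi=-\int_0^u\Gamma\big(u',\,A-u'+u'\ln|u'|\big)\,du' . \tag{10.4}$$

### 10.3. Approach to the separatrix

Each return changes $u$ by a quantity of order $\varepsilon$, always in the same direction. Let $\Phi$ be the time-$\varepsilon$ map of $Y$. In the coordinates $(\psi,A)$ it is a translation. For $|u|\ge C\varepsilon$, Taylor's formula gives
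$$|P-\Phi|\le C\varepsilon^2L/|u|,\qquad |DP-D\Phi|\le C\varepsilon^2L/u^2 .$$
By (10.4), the derivatives of the map $(u,\sigma)\mapsto(\psi,A)$ and of its inverse are $O(L)$ there. The second derivatives of this map are $O(L^2/|u|)$. So in the coordinates $(\psi,A)$,
$$|A\circ P-A|\le C\varepsilon^2L^2/|u|,\qquad DP=\mathrm{Id}+O(\varepsilon^2L^4/u^2). \tag{10.5}$$

The first estimate sums to $O(\varepsilon L^3)$. There are $O(1)$ returns with $\varepsilon^K\le|u|\le C\varepsilon$, and each changes $A$ by $O(\varepsilon L)$.

The flux of area through the section is $\varepsilon^{-1}du\,d\sigma$ to leading order. So the initial points whose trajectories meet the strip $|u|<\varepsilon^K$ have $dz$-measure $O(\varepsilon^{K-2})$. The same argument applies to $\mathcal K^{-1}$, and $K$ is arbitrary. This proves (a).

The second estimate in (10.5) shows that, on each side of the separatrix, the composition of all returns with $|u|\ge c\varepsilon^{2/3}$ has derivative
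$$\mathrm{Id}+O(\varepsilon^{1/3}L^4). \tag{10.6}$$

### 10.4. The crossing

We first prove (c) on a larger domain, with $\ell_1=\varepsilon^{-1/20}$ in place of $\ell$. Consider initial points with $|y-y_0|\le\ell_1$ and $0\le\varphi\le1$. After a number of returns common to all of them, they reach points $(u_0,\sigma_0)$ with $|u_0|\approx\varepsilon^{2/3}$.

Let $\tilde\xi$ be the value of $-\psi/\varepsilon$ at that moment. By (10.2) and (10.6),
$$d\tilde\xi=d\varphi+\beta^-dy+O(\varepsilon^{1/3}L^4).$$
So for a suitable $\xi_0$ we have $\tilde\xi=\xi+O(\varepsilon^{1/3}L^4\ell_1)$. Assume that $\langle\xi\rangle\ge1/\ell_1$.

Consider the next $M=2\lfloor\tilde\xi\rfloor$ returns $(u_j,\sigma_j)$, keeping $M$ fixed when differentiating. Their number is of order $\varepsilon^{-1/3}$. From (10.3) and (10.4) we get by induction
$$\sigma_j=\sigma_0+O(\varepsilon^{2/3}L),\qquad u_j=\varepsilon\kappa(\tilde\xi-j)+O(\varepsilon^{4/3}L).$$
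The partial fraction expansion of the cotangent now gives
$$\sum_{j<M}\frac\varepsilon{|u_j|}\le C\ell_1,\qquad \sum_{j<M}\frac\varepsilon{u_j}=\frac\pi\kappa\cot\pi\tilde\xi+O(\varepsilon^{1/3}L\ell_1^2).$$

Take a tangent vector at $(u_0,\sigma_0)$ of unit length in the coordinates $(\psi,A)$. By (10.3), one return subtracts $\varepsilon\,\delta u_j/u_j$ from $\delta\sigma_j$ and then applies a matrix $\mathrm{Id}+O(\varepsilon)$. By induction, $|\delta\sigma_j|\le CL\ell_1$ and $\delta u_j=\delta u_0+O(\varepsilon^{2/3}L\ell_1)$. Therefore
$$\delta\sigma_M=\delta\sigma_0-\frac\pi\kappa\cot(\pi\tilde\xi)\,\delta u_0+O(\varepsilon^{1/3}L^2\ell_1^2).$$

At both ends we use the relations
$$\delta A=W_\sigma\,\delta\sigma+(W_u-\ln|u|)\,\delta u,\qquad \delta\psi=-\delta u/W_\sigma+O(|u|)\,\delta A .$$
The logarithms at the two ends agree up to $\ln|u_M/u_0|=O(\varepsilon^{1/3})$. So, with errors $O(\varepsilon^{1/3}L^C\ell_1^2)$,
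$$\delta\psi_M=\delta\psi_0,\qquad \delta A_M=\delta A_0-\kappa f'(\tilde\xi)\,\delta\psi_0 .$$

Combine this with (10.2) and (10.6) on both sides of the separatrix, and replace $\tilde\xi$ by $\xi$. For $(\bar\varphi,\bar y)=\mathcal K(z)$ we obtain
$$d\bar y=dy+\kappa f'(\xi)\,d\xi,\qquad d\bar\varphi=d\xi+\beta^+d\bar y,$$
with errors $O(\varepsilon^{1/3}L^C\ell_1^3)$.

In the coordinates $(\xi,y)$ our domain is a rectangle of diameter $O(\ell_1)$. Integration gives (4.1) with error $O(\varepsilon^{2/15}L^C)$, except that $\bar y$ may contain an additive constant $c_*$. By (a), $c_*=O(L^5)$.

It remains to show that $c_*$ is small. Let $w(y)$ be the point of $[y_0-\ell_1/2,\,y_0+\ell_1/2]$ nearest to $y$. Since $\mathcal K$ preserves area,
$$\int\big(w(\bar y)-w(y)\big)\,dz=0 .$$
By (a), the neighbourhoods of the two ends of this interval and the strip $\langle\xi\rangle<1/\ell_1$ contribute $O(L^{10})$. Since $\int f=0$, the rest contributes $\ell_1c_*+O(L^{10})$. Thus $c_*=O(L^{10}/\ell_1)$. All errors are smaller than $\ell^{-20}=\varepsilon^{1/50}$, which proves (c). ∎
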